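\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\newtheorem{defn}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\fF}{\mathcal F}
\newcommand{\zZ}{\mathcal Z}
\newcommand{\Cpx}{\mathrm{Cpx}}
\newcommand{\ACpx}{\mathrm{ACpx}}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Int}{\operatorname{int}}
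\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\defin}{\textbf}

\title[Curve counting and integrability]{Curve counting in complex and
almost complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that counting curves in almost complex manifolds is equivalent to
counting curves in complex manifolds: in every dimension, the natural map between
the corresponding Grothendieck groups of $1$-cycles is an isomorphism.  In complex
dimension three this was conjectured by Pardon.  It follows that every curve
enumeration theory for families of complex manifolds extends uniquely to
pseudoholomorphic curves.  In particular, stable pair invariants with arbitrary
descendents are defined for all closed symplectic $6$-manifolds, and those of a
projective threefold depend only on its symplectic deformation class.  The proofs
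rest on an approximation theorem, which makes an almost complex structure
integrable near any approximately holomorphic curve of bounded area by a
perturbation that is uniformly small and varies continuously with the curve.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsubsection*{Motivation}
Holomorphic curves are counted in two settings.  Almost complex structures are
flexible, and a generic one has very well-behaved curves.  In dimension six,
Wendl \cite{Wendl} proved that even the multiple covers are as nondegenerate as
they can be, so that Gromov-Witten invariants in Calabi-Yau classes become finite
sums over embedded curves.  Integrable structures are rigid, but they have
coherent sheaves, and with them the integer-valued invariants of Donaldson-Thomas
type \cite{MNOP,PT}.  One would like to use both kinds of tools on the same
problem.  The following examples show why this is not straightforward.

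\begin{example}
\label{ex:weights}
Let $C$ be a super-rigid embedded curve in an almost complex $6$-manifold.  Its
multiples $mC$ are isolated among $J$-holomorphic cycles, and they ought to have
stable pair invariants.  But a generic $J$ has no holomorphic functions with
which to define sheaves.  One can make $J$ integrable near~$C$, but this changes
the normal Cauchy-Riemann operator and may destroy super-rigidity
(cf.~\cite{BP}), so the counting problem does not survive.
\end{example}

\begin{example}
\label{ex:walls}
In a family of almost complex structures, embedded curves can break off from
multiple covers along walls of real codimension one
\cite[\S 2.4]{Wendl}, \cite{Taubes,BS}.  In a complex analytic family, cycle
spaces are analytic and have no such walls.  So there is no hope of identifying
the cycle spaces of the two settings.  At best one can identify the counts that
they support.
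\end{example}

Pardon \cite{Pardon} found a precise way to ask whether this can be done.  He
organized all curve counting problems in families of complex threefolds, modulo
deformation, into a \emph{Grothendieck group of $1$-cycles}
$H^*_c(\zZ/\Cpx_3)$, on which Gromov-Witten and stable pair invariants are
homomorphisms.  Adapting the method of Ionel and Parker \cite{IP}, he computed
the version of this group for semi-Fano cycles in virtual dimension zero, and
deduced the MNOP conjecture for threefolds with nef anticanonical bundle.  Karpov
and Thimm \cite{KT} have since carried this program over to Calabi-Yau fourfolds.
For the full group no computation is in sight.  Pardon nevertheless conjectured
\cite[Conjecture~1.5]{Pardon} that it is unchanged when complex threefolds are
replaced by almost complex ones, calling this statement ``rather wild.''

\subsubsection*{Results}
Theorem~\ref{thm:main} below proves this conjecture.  It holds in all dimensions
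and with marked points, and it involves no positivity assumption.  Thus any
invariant defined by algebro-geometric means for families of complex manifolds
acquires a unique almost complex counterpart.  Theorems~\ref{thm:pairs}
and~\ref{thm:structure} apply this to stable pairs.  A symplectic theory of stable
pairs for Calabi-Yau $3$-folds was proposed by Doan and Walpuski
\cite[\S 7]{DWassoc}, in the form of a count of embedded curves with
gauge-theoretic weights.  We obtain a theory for all closed symplectic
$6$-manifolds, including descendents, and in Calabi-Yau classes it does take the
form of a weighted count of embedded curves.  Everything is deduced from an
approximation result, Theorem~\ref{thm:approx}.

\subsubsection*{The difficulty}
Integrable structures near thin sets can be found by an $h$-principle
\cite{Landweber}, and near a single pseudoholomorphic curve by direct
constructions (see e.g.~\cite{Sikorav} in dimension four).  Pardon's
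\emph{graph trick} \cite[\S 1.3]{Pardon} allows the ambient structure to depend
on the cycle being counted.  The obstacle to combining these ideas is a
circularity.  Changing $J$ moves the curves, possibly by much more than the width
of the region in which $J$ has been made integrable.  One must therefore treat all
\emph{approximately} holomorphic cycles at once.  These form an
infinite-dimensional family with uncontrolled singularities, and the perturbation
must be smaller than the error allowed in the word ``approximately.''

We resolve this by working at a small length scale~$r$.  Cycles that are
holomorphic up to an error $\sqrt r$ look, at that scale, like analytic curves
in~$\CC^n$.  Every compact subset of such a curve has arbitrarily small Stein
neighborhoods, on which one can solve for holomorphic coordinates with linear
estimates.  This lets us make $J$ integrable near the cycle in a bounded number of
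steps, at a total cost of $O(r)$, which is much less than~$\sqrt r$.  The choices
made in each step form a convex set, so the dimension of the parameter space never
enters the estimates.

\subsubsection*{Outlook}
We do not compute the Grothendieck group.  The MNOP conjecture for arbitrary
families and its descendent form \cite{PP} are not proved here, though
Theorem~\ref{thm:main} makes almost complex methods available for both.  It would
also be interesting to have an analogue for families with a holomorphic volume
form, as used in \cite{KT}.

\subsection{Comparison and invariance theorems}
\label{sec:theorems}

For a family $X\to B$ of complex or almost complex manifolds of real
dimension~$2n$, let $\zZ_k(X/B)$ be the space of compact holomorphic $1$-cycles in
the fibers, together with $k$ marked points in the same fiber.  A counting problem
is a compactly supported class in the bivariant group $H^*_c(\zZ_k(X/B)/B)$.
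Taking the colimit over all families gives groups $H^*_c(\zZ_k/\Cpx_n)$ and
$H^*_c(\zZ_k/\ACpx_n)$; see \S\ref{sec:defn}.  We omit the subscript when $k=0$.

\begin{theorem}[comparison]
\label{thm:main}
For all $n\ge1$ and $k\ge 0$, the natural map
$$
H^*_c(\zZ_k/\Cpx_n)\longrightarrow H^*_c(\zZ_k/\ACpx_n)
$$
is an isomorphism.  Hence every homomorphism defined on the first group extends
uniquely to the second.
\end{theorem}

The case $n=3$, $k=0$ is Pardon's conjecture.  Stable pair theory provides
homomorphisms $\PT:H^*_c(\zZ/\Cpx_3)\to\ZZ((q))$ and, for each
$\mathbf a=(a_1,\dots,a_k)$, descendent homomorphisms
$\PT_{\mathbf a}:H^*_c(\zZ_k/\Cpx_3)\to\QQ((q))$, recalled in
\S\ref{sec:applications}.  We keep the same names for their extensions.

Let $(M,\omega)$ be a closed symplectic $6$-manifold, $J$ a tame almost complex
structure and $A\in H_2(M)$.  The cycles homologous to $A$ form a compact open
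set, whose characteristic function we denote by~$1_A$.  For
$\gamma_1,\dots,\gamma_k\in H^*(M)$, define
$$
\PT\big(M,A;\ch_{a_1}(\gamma_1)\cdots\ch_{a_k}(\gamma_k)\big):=
\PT_{\mathbf a}\big(1_A\cup\mathrm{ev}_1^*\gamma_1\cup\dots\cup
\mathrm{ev}_k^*\gamma_k\big).
$$

\begin{theorem}[stable pairs]
\label{thm:pairs}
This series is independent of $J$ and invariant under deformations of~$\omega$.
If $(M,\omega)$ is a projective threefold with a K\"ahler form, it is the usual
descendent stable pair series.
\end{theorem}

\begin{cor}
If two projective threefolds are symplectically deformation equivalent, then all
their descendent stable pair invariants agree. \qed
\end{cor}

Next, let $\mu$ be a cohomology class on the space of all integral $2$-cycles
in~$M$ with the flat topology.  The basic examples are products of primary
insertions, which are obtained from classes on $M$ by integrating over the cycle
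(cf.~\cite{Almgren}).  Write $\PT(M,A;\mu)$ and $\GW(M,A;\mu)$ for the values on
$1_A\cup\mu$ of the extensions of Pardon's homomorphisms $\PT$ and~$\GW$.

\begin{theorem}[structure]
\label{thm:structure}
Let $(M,\omega)$ be a closed symplectic $6$-manifold, $A\in H_2(M)$ and
$d:=c_1(A)$.
\begin{enumerate}
\item The series $\PT(M,A;\mu)$ is a rational function of~$q$, and
$$
(-q)^{-d/2}\,\PT(M,A;\mu)=(-iu)^d\,\GW(M,A;\mu)\quad\text{under}\quad -q=e^{iu}.
$$
\item If $d=0$ and $J$ is a generic compatible structure, then
$$
\PT(M,A;1)=\sum_{z=\sum m_iC_i}\ \prod_i w_{m_i}(C_i).
$$
The sum is over the finitely many $J$-holomorphic cycles homologous to~$A$, whose
components are embedded and disjoint.  The weight $w_m(C)\in\ZZ((q))$ depends
only on $m$ and the normal Cauchy-Riemann operator of~$C$.
\end{enumerate}
\end{theorem}

Part~(2) answers the question in Example~\ref{ex:weights}.  It is an integral
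counterpart of Wendl's localization formula \cite[Corollary~1.6]{Wendl}.

\begin{remark}
Theorems~\ref{thm:main} and~\ref{thm:approx} make no use of virtual classes.
Theorems~\ref{thm:pairs} and~\ref{thm:structure} take as input the moduli spaces
and virtual classes for analytic families from \cite{Pardon}, on the same footing
as that paper (see its Remark~1.8).  In Theorem~\ref{thm:structure}, $\GW$ is the
unique extension of the analytic theory.  Any symplectic construction that works
in families and agrees with the analytic one on complex families must give the
same numbers, but we do not verify these properties for a particular construction.
\end{remark}

The paper is organized as follows.  In \S\ref{sec:idea} we state the approximation
theorem and a compactness result, and deduce
Theorems~\ref{thm:main}--\ref{thm:structure} from them.  Compactness is proved in
\S\ref{sec:cycles}.  The complex analysis needed for the approximation theorem is
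collected in \S\ref{sec:local}, and the theorem is proved in \S\ref{sec:proof}.
Two formal lemmas are left to the appendix.

\section{The main idea}
\label{sec:idea}

\subsection{Some definitions}
\label{sec:defn}

Throughout, $B$ is a compact polyhedron.  A \defin{smooth family} over $B$ is a
second countable Hausdorff space $X$ with a map $\pi:X\to B$ and an atlas of
homeomorphisms over $B$ onto open subsets of $B\times\RR^{2n}$.  Transition maps
are required to be smooth along the fibers, with all fiber derivatives jointly
continuous, and the same regularity is required of tensors.  The fibers $X_b$ may
be noncompact or empty.  An \defin{almost complex family} is a smooth family with
an almost complex structure $J$ on its fibers.

A triangulation realizes $B$ in a real affine space via barycentric coordinates.
Let $B_\CC$ be the union of the complex affine spans of its simplices.  A function
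on an open subset of $B\times\CC^n$ is \defin{analytic} if, for some
triangulation, it is locally the restriction of a holomorphic function on
$B_\CC\times\CC^n$.  Analyticity survives subdivision, and piecewise linear (PL)
functions on $B$ are analytic.  A \defin{complex family} is a family with an atlas
whose transition maps are analytic with respect to one triangulation.  Germs of
analytic functions extend uniquely to $B_\CC\times\CC^n$.  The gluing argument of
Whitney and Bruhat \cite{WB} therefore shows that a complex family is the
restriction to $B$ of a separated holomorphic submersion $X_\CC\to B_\CC$, unique
near~$X$.  Such submersions are the families used in \cite{Pardon}.

A \defin{$J$-holomorphic cycle} is a finite sum $z=\sum m_iC_i$ of distinct simple
closed $J$-holomorphic curves with positive integer coefficients, regarded as a
current.  A \defin{marked cycle} $c=(b,z,x_1,\dots,x_k)$ consists of a cycle $z$
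in $X_b$ and points $x_i\in X_b$.  Its support $|c|$ is the union of $\supp z$ and
the~$x_i$.  We topologize the set $\zZ_k(X/B)$ of marked cycles by asking that $b$
and the $x_i$ converge, that the currents converge weakly, and that the supports
converge in the Hausdorff sense within a compact subset of~$X$.  This space is
locally compact by Proposition~\ref{prop:compact} below.

For a locally compact space $\pi:Z\to B$, set
$$
H^*_c(Z/B):=H^*_c(Z;\pi^*\DD_B),
$$
where $\DD_B$ is the dualizing complex of~$B$.  This is the homology of $B$ with
coefficients in compactly supported cochains on the fibers.  A \defin{morphism}
$(X_0\to B_0)\to(X\to B)$ consists of a PL embedding $\iota:B_0\to B$ and an open
embedding of families $X_0\to X|_{B_0}$.  It induces a map
$$
H^*_c(\zZ_k(X_0/B_0)/B_0)\to H^*_c(\zZ_k(X/B)/B)
$$
via extension by zero and $\iota_*\DD_{B_0}\to\DD_B$.  The colimits over complex
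and almost complex families are $H^*_c(\zZ_k/\Cpx_n)$ and $H^*_c(\zZ_k/\ACpx_n)$
respectively.  The next two lemmas are proved in Appendix~\ref{sec:formal}.

\begin{lemma}
\label{lemma:homotopy}
Let $X\to B\times[0,1]$ be a family and $\Theta$ a compactly supported class on its
cycle space with coefficients in the pullback of~$\DD_B$.  Then the restrictions
of $\Theta$ over $B\times\{0\}$ and $B\times\{1\}$ have the same image in the
group of~$X$, and hence in the colimit.
\end{lemma}

\begin{lemma}
\label{lemma:onefamily}
Suppose $X_0\to B_0$ is a complex family and
$\alpha\in H^*_c(\zZ_k(X_0/B_0)/B_0)$ vanishes in $H^*_c(\zZ_k/\ACpx_n)$.  Then
$\alpha$ vanishes in $H^*_c(\zZ_k(X/B)/B)$ for some almost complex family $X$ over
$B\supset B_0$ that is a complex family over a neighborhood of $B_0$ and satisfies
$X|_{B_0}=X_0$.
\end{lemma}

\begin{remark}
By Lemma~\ref{lemma:homotopy}, the relations given by open embeddings and by
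subdivision follow from those given by inclusions of simplicial complexes: use the
family $(X\times[0,1))\cup(X_0\times\{1\})$, or a triangulation of the cylinder.
So for $k=0$ our complex group is that of \cite{Pardon}.  One could also require
almost complex families to be piecewise smooth in~$b$; the proofs below apply
equally with that convention.
\end{remark}

\subsection{An approximation theorem}
\label{sec:statement}

Fix an almost complex family $X\to B$ with a fiberwise Hermitian metric, whose
fundamental $2$-form is denoted by~$\sigma$.  Fix also a compact set
$X_1\subset X$ and a number $\Lambda>0$.

A marked cycle in $X_b$ is \defin{$\delta$-holomorphic} if it is
$J'$-holomorphic for some smooth almost complex structure $J'$ on $X_b$ with
$|J'-J|\le\delta$.  We always take $\delta$ so small that the area of such a cycle
is at most $2\int_z\sigma$.  Consider all tuples $(b,T,\Sigma,x_1,\dots,x_k)$
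consisting of a point $b\in B$, a $2$-current $T$ of mass at most $2\Lambda$
supported in $X_b\cap X_1$, a closed subset $\Sigma\subset X_b\cap X_1$, and points
$x_i\in X_b\cap X_1$.  With the weak and Hausdorff topologies, they form a compact
metrizable space.  In this space, let
$$
\cC_\delta:=\text{closure of }\Big\{c\ \Big|\ c\text{ is $\delta$-holomorphic},\
|c|\subset X_1,\ \textstyle\int_z\sigma\le\Lambda\Big\},
$$
where $c$ is identified with the tuple having $T=z$ and $\Sigma=|c|$.  We write
$|c|:=\Sigma$ for arbitrary $c\in\cC_\delta$ as well.

Suppose we are given sets $S_\nu\subset X_{b_\nu}$ and scales $r_\nu\to0$.  Choose
a subsequence, points $x_\nu\in X_{b_\nu}$ converging to some $x\in X$, and a chart
near~$x$.  A Kuratowski limit of the sets $(S_\nu-x_\nu)/r_\nu\subset\RR^{2n}$ is
called a \defin{blow-up limit}.  It is \defin{holomorphic} if it is contained in a
closed analytic subset of dimension at most one in the complex vector space
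$(\RR^{2n},J(x))$.

\begin{prop}
\label{prop:compact}
\
\begin{enumerate}
\item Any sequence of $\delta_\nu$-holomorphic marked cycles with
$\delta_\nu\to0$, bounded area and supports in a compact set has a subsequence
converging to a $J$-holomorphic marked cycle.
\item If $r_\nu\to0$ and $c_\nu\in\cC_{\sqrt{r_\nu}}$, then every blow-up limit of
the sets $|c_\nu|$ at the scales $r_\nu$ is holomorphic.
\end{enumerate}
\end{prop}

Put $I:=[-1,2]$.  We regard $X\times I^N$ as an almost complex family over
$P:=B\times I^N$.

\begin{defn}
A collection of compact sets $L_r\subset X_1\times I^{N(r)}$, given for all small
$r>0$, is \defin{asymptotically holomorphic} if for all sequences $r_\nu\to0$ and
$p_\nu\in B\times I^{N(r_\nu)}$, every blow-up limit of the fibers
$(L_{r_\nu})_{p_\nu}$ at the scales $r_\nu$ is holomorphic.
\end{defn}

No bound on $N(r)$ is assumed.  The following is the technical heart of the paper.

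\begin{theorem}[approximation]
\label{thm:approx}
Let $(L_r)$ be asymptotically holomorphic.  Let $B_0\subset B$ be a possibly empty
subpolyhedron, over a neighborhood of which $X$ is a complex family.  Then there
is a constant $C$ such that for all small~$r$, with $N=N(r)$, there exist an almost
complex structure $J'$ on $X\times I^N\to P$ and an open set $Y\supset L_r$ with
the following properties:
\begin{enumerate}
\item $|J'-J|\le Cr$ everywhere;
\item $Y\to P$ is a complex family with underlying almost complex structure~$J'$;
\item over $B_0\times I^N$, $Y$ is the given complex family $X|_{B_0}\times I^N$.
\end{enumerate}
\end{theorem}

To interpolate between nearby almost complex structures we will use the map
$$
\Pi(S):=S\,(-S^2)^{-1/2},
$$
defined on endomorphisms whose square is close to~$-1$.  It is smooth, commutes
with conjugation, takes values in complex structures, and fixes each of them.

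\subsection{Proof of the comparison theorem modulo approximation}
\label{sec:mainproof}

We assume Proposition~\ref{prop:compact} and Theorem~\ref{thm:approx}, and keep
the notation of \S\ref{sec:statement}.

\medskip
\textbf{Step 1: Extending classes to approximate cycles.}
Let $O_\delta\subset\cC_\delta$ be the open subset on which
$|c|\subset\Int X_1$ and $T(\sigma)<\Lambda$.  By
Proposition~\ref{prop:compact}(1), $\bigcap_{\delta>0}\cC_\delta=\cC_0$ consists
of $J$-holomorphic marked cycles.  Thus $O_0$ is an open subset of $\zZ_k(X/B)$,
and these subsets exhaust $\zZ_k(X/B)$ as $X_1$ and $\Lambda$ increase.  The
locally compact spaces $O_\delta$ are nested, each is closed in the larger ones,
and their intersection is~$O_0$.  Continuity of compactly supported sheaf
cohomology \cite[Chapter~II]{Bredon} gives
\begin{equation}
\label{eqn:continuity}
H^*_c(O_0;\pi^*\fF)=\varinjlim_{\delta\to0}H^*_c(O_\delta;\pi^*\fF)
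\end{equation}
for every bounded complex of sheaves $\fF$ on~$B$.

\medskip
\textbf{Step 2: Recording the cycle in the parameter space.}
For small $r>0$, set $\delta:=\sqrt r$.  We claim that there is a continuous map
$s:\cC_\delta\to[0,1]^{N}$, for some $N=N(r)$, with the following property: if
$c,c'$ lie over the same point $b$ and $s(c)=s(c')$, then $|c'|$ lies in the
$r^2$-neighborhood of $|c|$ in~$X_b$.  Indeed, the set of pairs over a common point
for which this conclusion fails has compact closure disjoint from the diagonal.
Finitely many continuous functions therefore separate all such pairs.  Define
$$
L_r:=\{(x,s(c))\mid c\in\cC_\delta,\ x\in|c|\}\subset X_1\times I^N.
$$
This set is compact.  Each nonempty fiber lies in the $r^2$-neighborhood of a
single~$|c|$, so $(L_r)$ is asymptotically holomorphic by
Proposition~\ref{prop:compact}(2).  Let $J'$ and $Y$ be given by
Theorem~\ref{thm:approx}, and put
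$$
J_\tau:=\Pi\big((1-\tau)J+\tau J'\big),\qquad\tau\in[0,1].
$$
Since $|J_\tau-J|=O(r)$, we have $|J_\tau-J|\le\delta$ for all $\tau$ once $r$ is
small.

\medskip
\textbf{Step 3: The graph construction.}
The structures $J_\tau$ form an almost complex family over $P\times[0,1]$.  Let
$\widetilde O$ be the open subset of its cycle space on which
$|c|\subset\Int X_1$ and $\int_z\sigma<\Lambda$.  Forgetting the parameters
$y\in I^N$ and $\tau$ gives a map $j:\widetilde O\to O_\delta$.  This map is
proper.  To see this, note that the corresponding closed conditions define a
compact set of cycles, by Proposition~\ref{prop:compact}(1) for the family
$(J_\tau)$.  That set maps continuously to~$\cC_\delta$, and $\widetilde O$ is the
preimage of~$O_\delta$.

Let $\theta\in H^N(\RR^N,\RR^N\setminus0)$ be the generator, and define
$$
e:\widetilde O\to\RR^N,\qquad e:=y-s\circ j.
$$
For $\alpha_\delta\in H^*_c(O_\delta;\pi^*\fF)$, the product
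$$
\Theta(\alpha_\delta):=j^*\alpha_\delta\cup e^*\theta
$$
has compact support in $e^{-1}(0)$.  It therefore defines a class in
$H^{*+N}_c(V;\pi^*\fF)$ for every open neighborhood $V$ of $e^{-1}(0)$, naturally
in $V$ and~$\fF$.  We always take $V$ to lie over the interior of~$I^N$, where
$\DD_P$ is the pullback of $\DD_B[N]$.  For $\fF=\DD_B$, the restrictions
$\Theta_0,\Theta_1$ to $\tau=0,1$ are then counting problems over~$P$.  They have
the following properties.

\begin{enumerate}
\item[(a)] \emph{$\Theta_0(\alpha_\delta)$ is the image of
$\alpha:=\alpha_\delta|_{O_0}$ under the inclusion $B\times\{0\}\subset P$.}
At $\tau=0$ we have $\widetilde O=O_0\times I^N$.  The maps $y-ts$, for
$t\in[0,1]$, vanish only where $y\in[0,1]^N$.  Hence
$\Theta_0(\alpha_\delta)=\alpha\cup y^*\theta$, which is the stated image.
\item[(b)] \emph{$\Theta_1(\alpha_\delta)$ is a counting problem in the complex
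family~$Y$.}  If $e$ vanishes at a cycle~$c$ in the fiber over $(b,y)$, then
$y=s(c)$, so $|c|\subset(L_r)_{(b,y)}\subset Y$.  At $\tau=1$ we may thus take $V$
to be an open subset of $\zZ_k(Y/P)$.
\end{enumerate}

\medskip
\textbf{Step 4: Surjectivity.}
Let $\alpha\in H^*_c(\zZ_k(X/B)/B)$, and take $B_0=\emptyset$.  For $X_1$ and
$\Lambda$ large, $\alpha$ comes from~$O_0$.  By \eqref{eqn:continuity} it extends
to a class $\alpha_\delta$ for all small~$r$.  By (a) and
Lemma~\ref{lemma:homotopy}, the classes $\alpha$, $\Theta_0(\alpha_\delta)$ and
$\Theta_1(\alpha_\delta)$ agree in $H^*_c(\zZ_k/\ACpx_n)$.  The last of them comes
from a complex family by~(b).

\medskip
\textbf{Step 5: Injectivity.}
Using disjoint unions, any element of the complex group is represented by a class
$\alpha$ in a single complex family $X_0\to B_0$.  Suppose it vanishes in the
almost complex group, and choose $X\to B$ as in Lemma~\ref{lemma:onefamily}.  Let
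$\fF_0:=\iota_*\DD_{B_0}$, with its natural map $\kappa:\fF_0\to\DD_B$.  Then
$\alpha$ is a class on $\zZ_k(X/B)$ with coefficients in $\pi^*\fF_0$, and
$\kappa_*\alpha=0$.  This relation already holds on $O_0$ if $X_1$ and $\Lambda$
are large.  By \eqref{eqn:continuity}, for small $r$ there is an extension
$\alpha_\delta\in H^*_c(O_\delta;\pi^*\fF_0)$ with $\kappa_*\alpha_\delta=0$.

Carry out Steps~2 and~3 relative to~$B_0$.  Naturality gives
\begin{equation}
\label{eqn:vanish}
\kappa_*\Theta_1(\alpha_\delta)=\Theta_1(\kappa_*\alpha_\delta)=0
\quad\text{in}\quad H^*_c(\zZ_k(Y/P)/P).
\end{equation}
The class $\Theta_1(\alpha_\delta)$ has coefficients in $\fF_0$, so it is a
counting problem for the restriction of $Y$ to $B_0\times I^N$, and $\kappa_*$ is
the map induced by the inclusion into~$Y$.  That restriction is the complex family
$X_0\times I^N$, on which $J'=J$.  The computation in (a) thus identifies
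$\Theta_1(\alpha_\delta)$ with the image of $\alpha$ under
$X_0\times\{0\}\subset X_0\times I^N$.  So \eqref{eqn:vanish} says that a morphism
of complex families $X_0\to Y$ sends $\alpha$ to zero.  This proves
Theorem~\ref{thm:main}. \qed

\subsection{Applications to stable pairs}
\label{sec:applications}

We use the following input from \cite{Pardon}.  For a complex family of threefolds
$X\to B$, the space $\mathcal P_\ell(X/B)$ of stable pairs with Euler
characteristic $\ell$ is proper over $\zZ(X/B)$, and over a given compact set it is
empty for $\ell\ll0$.  It has a relative virtual class that is compatible with
base change and open embeddings.  The resulting map $\PT$ is a ring homomorphism,
the product being given by disjoint union of threefolds, and so is the analogous
map $\GW:H^*_c(\zZ/\Cpx_3)\to\QQ((u))$.  Finally, \cite[Theorem~1.7]{Pardon}
states that the conclusion of Theorem~\ref{thm:structure}(1) holds for every class
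of Chern number $d$ that comes from the open locus of \emph{semi-Fano} cycles,
meaning those whose components all have $c_1\ge0$.

Let $\mathbb F_i$ denote the universal sheaf on the $i$th factor of
$\mathcal P_\ell\times_BX^k$, and let $\mathrm{pr}$ be the projection
to~$\mathcal P_\ell$.  Pulling back $\alpha\in H^*_c(\zZ_k(X/B)/B)$ to this space,
we set
$$
\PT_{\mathbf a}(\alpha):=\sum_\ell q^\ell
\int_{[\mathcal P_\ell(X/B)]^{\mathrm{vir}}}
\mathrm{pr}_*\Big(\alpha\cup\prod_{i=1}^k\ch_{a_i}(\mathbb F_i)\Big).
$$
Every operation here commutes with morphisms of families, so $\PT_{\mathbf a}$
descends to $H^*_c(\zZ_k/\Cpx_3)$.

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Let $J_t$ be a path of almost complex structures tamed by symplectic
forms~$\omega_t$.  The $J_t$-holomorphic cycles homologous to $A$ have uniformly
bounded area.  By Proposition~\ref{prop:compact}(1) they form a compact open subset
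of the cycle space over $[0,1]$.  Lemma~\ref{lemma:homotopy} shows that
$1_A\cup\prod_i\mathrm{ev}_i^*\gamma_i$ defines the same element of
$H^*_c(\zZ_k/\ACpx_3)$ at both ends.  If $M$ is projective, we may use its
integrable structure, and then the formula for $\PT_{\mathbf a}$ is the usual
definition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
As in the previous proof, the class $1_A\cup\mu$ is independent of~$J$.  Choose $J$
generic, so that every simple curve has index $2c_1\ge0$.

For (1), apply Step~4 with $B$ a point and $X_1=M$.  We claim that for small
$\delta$, every $\delta$-holomorphic cycle of area at most $2\Lambda$ has
$c_1\ge0$.  Otherwise Proposition~\ref{prop:compact}(1) would produce a
$J$-holomorphic cycle with $c_1\le-1$.  Applying the claim to each component, we
see that the set $V$ in (b) consists of semi-Fano cycles.  So the preimage of
$1_A\cup\mu$ in $H^*_c(\zZ/\Cpx_3)$ comes from the semi-Fano locus.  It has Chern
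number~$d$, since the isomorphism respects the grading by Chern number.  Now apply
Pardon's theorem.

For (2), every component of a cycle homologous to $A$ has $c_1=0$.  For generic
$J$, simple curves with $c_1=0$ are embedded, pairwise disjoint and super-rigid
\cite[Theorem~A]{Wendl}.  Only finitely many of them have area at most
$\omega(A)$: they lie in finitely many homology classes by compactness, and each
class contains finitely many by \cite[Theorem~1.6]{DW}.  Thus $1_A$ is a finite sum
of characteristic functions of isolated cycles $\sum m_iC_i$.  Each summand is the
product of the classes $1_{m_iC_i}$ in disjoint tubular neighborhoods.  The
isomorphism of Theorem~\ref{thm:main} preserves products, so it remains to show
that $1_{mC}$ depends only on $m$ and the normal operator $\mathbf D$ of~$C$.

Choose the tubular neighborhood to contain no other curve from our finite list,
and identify it with a disk bundle in the normal bundle~$N_C$.  Let $J_\lambda$ be
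the pullback of $J$ under multiplication by $\lambda\in(0,1]$.  By
\cite[Appendix~B]{Wendl}, this family extends to $\lambda=0$, with limit a
structure $J_{\mathbf D}$ determined by~$\mathbf D$.  The closed
$J_{\mathbf D}$-holomorphic curves are given by elements of the kernels of
pullbacks of $\mathbf D$ to branched covers, so by super-rigidity they all lie in
the zero section.  It follows that for every $\lambda\in[0,1]$, the only
$J_\lambda$-holomorphic cycle homologous to $mC$ is $mC$ itself.  By
Lemma~\ref{lemma:homotopy}, $1_{mC}$ equals the corres\-pond\-ing class in
$(N_C,J_{\mathbf D})$.  We define $w_m(C)$ to be the value of $\PT$ on that class.
\end{proof}

\section{Approximately holomorphic cycles}
\label{sec:cycles}

In this section we prove Proposition~\ref{prop:compact}.  The estimates are
variants of the usual monotonicity lemma.  What matters is that they use no
derivatives of the perturbed structure.

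\begin{lemma}
\label{lemma:area}
Given $K\ge0$, there are constants $c,C,\delta_0,\rho_0>0$ with the following
property.  Let $z$ be the part of a $J'$-holomorphic cycle lying in the ball of
radius $\rho_1\le\rho_0$ in $\CC^n$, where $|J'(\xi)-i|\le\delta+K|\xi|$ and
$\delta\le\delta_0$.  Let $a(\rho)$ be its area in the ball of radius
$\rho\le\rho_1$, counted with multiplicity.  Then
$$
a(\rho)\le C\,(\rho/\rho_1)^{2-C\delta}\,a(\rho_1),
$$
and $a(\rho)\ge c\rho^2$ if $0\in\supp z$.
\end{lemma}

\begin{proof}
Let $\lambda_0$ be the radial primitive of the standard symplectic form, so
$|\lambda_0(\xi)|=|\xi|/2$.  For almost every $\rho$, the slice $\partial_\rho z$
by the sphere of radius $\rho$ is a finite union of closed curves.  Its total
length satisfies $\ell(\rho)\le a'(\rho)$ by the coarea formula.  Inside that
sphere the tangent planes of $z$ are within $O(\delta+\rho)$ of complex lines, so
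Stokes' theorem gives
$$
a(\rho)\le\big(1+C_1(\delta+\rho)\big)\int_{\partial_\rho z}\lambda_0 .
$$
The integral is at most $\rho\,a'(\rho)/2$.  Hence
$a'/a\ge(2-2C_1\delta)/\rho-2C_1$ wherever $a>0$, and integrating from $\rho$ to
$\rho_1$ gives the upper bound.  The integral is also at most $\ell(\rho)^2$, since
the integral of $\lambda_0$ over a closed curve is translation invariant and is
therefore bounded by the square of its length.  Thus $a\le2(a')^2$ when $\delta_0$
and $\rho_0$ are small.  If $0\in\supp z$ then $a>0$, and integrating
$(\sqrt a)'\ge1/\sqrt8$ gives the lower bound.
\end{proof}

\begin{lemma}
\label{lemma:limit}
Let $J_\nu$ be almost complex structures on an open subset of $\RR^{2n}$ that
converge locally uniformly to a smooth structure~$J$.  Let $z_\nu$ be restrictions
to this set of $J_\nu$-holomorphic cycles, with locally bounded area.  Then a
subsequence converges to a closed locally integral current $T$ whose tangent planes
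are almost everywhere positively oriented $J$-complex lines, and
$\supp z_\nu\to\supp T$ in the Kuratowski sense.
\end{lemma}

\begin{proof}
The Federer-Fleming compactness theorem \cite[4.2.17]{Federer} gives the
limit~$T$.  Use a $J$-Hermitian metric with fundamental form~$\sigma$, and write
$\|T\|$ for the mass measure.  For any compactly supported continuous function
$f\ge0$, we have $\|z_\nu\|(f)\le(1+o(1))\,z_\nu(f\sigma)$.  Lower semicontinuity
of mass and Wirtinger's inequality then give
$$
\|T\|(f)\le\liminf\|z_\nu\|(f)\le\limsup\|z_\nu\|(f)\le T(f\sigma)\le\|T\|(f).
$$
Equality in Wirtinger's inequality proves the statement about tangent planes.  We
also see that $\|z_\nu\|\to\|T\|$.  The lower bound of Lemma~\ref{lemma:area} now
shows that every limit of points in $\supp z_\nu$ lies in $\supp T$.  The reverse
inclusion follows from weak convergence.
\end{proof}

We need two regularity theorems for such currents.  If $J$ is integrable, then
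$\supp T$ is an analytic curve, by King \cite{King}.  For smooth~$J$, a closed
integral $2$-current with compact support and positively oriented complex tangent
planes is a $J$-holomorphic cycle.  This follows from the work of De~Lellis,
Spadaro and Spolaor \cite{DSS} on semicalibrated currents, as explained by Doan and
Walpuski in \cite[\S 4 and the proof of Proposition~1.9]{DW}.

\begin{proof}[Proof of Proposition~\ref{prop:compact}]
For (1), pass to a subsequence along which the base points and marked points
converge, say with $b_\nu\to b$.  Apply Lemma~\ref{lemma:limit} in finitely many
charts covering the given compact set.  The transition maps converge smoothly, so
the local limits form a closed integral current with compact support in~$X_b$.  It
is a $J$-holomorphic cycle by the second regularity theorem.

For (2), let $x_\nu\to x$ be the centers of the blow-up, and work in a chart
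near~$x$.  Replace $c_\nu$ by an actual $\sqrt{r_\nu}$-holomorphic marked cycle in
a nearby fiber, so close to $c_\nu$ that the blow-up limit is unchanged.  Apply
Lemma~\ref{lemma:area} in affine coordinates centered at $x_\nu$ in which $J=i$ at
the center.  The numbers $K$ and $\rho_1$ can be taken independent of~$\nu$.  For
each fixed $R$ and all large $\nu$, the rescaled cycle has area at most
$$
C'r_\nu^{-2}(Rr_\nu)^{2-C\sqrt{r_\nu}}
$$
in the ball of radius~$R$.  This is bounded because $\sqrt r\log r\to0$.  The
rescaled almost complex structures converge locally uniformly to the constant
structure~$J(x)$.  By Lemma~\ref{lemma:limit} and King's theorem, the rescaled
supports subconverge to an analytic curve or to the empty set.  The marked points
add at most $k$ points to the limit.
\end{proof}

\section{Holomorphic coordinates near a curve}
\label{sec:local}

Write $\mathcal N_\epsilon(E)$ for the open $\epsilon$-neighborhood of
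$E\subset\CC^n$.  By a \defin{pseudoconvex domain} we mean a set
$\Omega=\{\psi<0\}$, not necessarily connected, that is relatively compact in an
open set on which $\psi$ is smooth and strictly plurisubharmonic.  We will use
Siu's theorem \cite{Siu}: a Stein subvariety of a complex space has a Stein open
neighborhood.

\begin{lemma}
\label{lemma:stein}
Let $\mathfrak E$ be a family of nonempty compact subsets of $\CC^n$ that is
compact in the Hausdorff metric.  Assume each member lies in a closed analytic
subset of dimension at most one.  For every $\epsilon>0$, there exist
$\epsilon'\in(0,\epsilon/4)$ and finitely many pseudoconvex domains $\Omega_j$ such
that every compact set $E$ within Hausdorff distance $\epsilon'$ of $\mathfrak E$
satisfies
$$
\mathcal N_{4\epsilon'}(E)\subset\Omega_j\subset\overline\Omega_j\subset
\mathcal N_\epsilon(E)\quad\text{for some $j$}.
$$
\end{lemma}

\begin{proof}
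Let $E_0\in\mathfrak E$ lie in the analytic set~$S$.  The complex space
$S\cap\mathcal N_{\epsilon/2}(E_0)$ has dimension at most one and contains no
compact curve, so it is Stein \cite{Narasimhan}.  By Siu's theorem it has a Stein
neighborhood in $\mathcal N_{\epsilon/2}(E_0)$.  A sublevel set of a strictly
plurisubharmonic exhaustion of this neighborhood is a pseudoconvex domain $\Omega$
with $E_0\subset\Omega\Subset\mathcal N_{\epsilon/2}(E_0)$.  Choose
$\eta=\eta(E_0)\in(0,\epsilon/4)$ with $\mathcal N_{6\eta}(E_0)\subset\Omega$.
Cover $\mathfrak E$ by finitely many Hausdorff balls of radius $\eta(E_0)$
about~$E_0$, and let $\epsilon'$ be the smallest of their radii.  Any $E$ as in the
statement is within $2\eta(E_0)$ of one of the centers, and both inclusions follow.
\end{proof}

\begin{remark}
This lemma is the reason the method applies to curves.  The sets $E_0$ are
\emph{arbitrary} compact subsets of analytic sets, and in higher dimensions the
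statement would fail by Hartogs' phenomenon.
\end{remark}

The next lemma is an interior version of Hamilton's stability theorem
\cite{Hamilton}.

\begin{lemma}
\label{lemma:coordinates}
Let $\Omega$ be a pseudoconvex domain and $K\subset\Omega$ a compact set.  There
are constants $\eta,C_0,C_1,\ldots>0$ such that the following holds for every
integrable structure $J'$ near $\overline\Omega$ with
$\|J'-i\|_{C^3(\overline\Omega)}<\eta$.  The manifold $(\Omega,J')$ is Stein, and
there is a $J'$-holomorphic map $f:\Omega\to\CC^n$ satisfying
$$
\|f-\mathrm{id}\|_{C^m(K)}\le C_m\|J'-i\|_{C^{m+2}(\overline\Omega)}
$$
for every $m$ for which the norm on the right is at most~$1$.
\end{lemma}

\begin{proof}
For small $\eta$, the functions $\psi$ and $|\xi|^2$ are strictly
$J'$-plurisubharmonic on~$\overline\Omega$.  Then $|\xi|^2-\log(-\psi)$ is a
strictly plurisubharmonic exhaustion, so $(\Omega,J')$ is Stein.  The K\"ahler form
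$\omega':=i\partial_{J'}\dbar_{J'}|\xi|^2$ is $C^2$-close to a flat one, hence
$\omega'+\operatorname{Ric}(\omega')\ge\omega'/2$.  H\"ormander's estimate with
weight $e^{-|\xi|^2}$, in the form \cite[Chapter~VIII, \S 6]{Demailly}, gives a
solution $h:\Omega\to\CC^n$ of $\dbar_{J'}h=\dbar_{J'}\xi$ with
$$
\|h\|_{L^2(\Omega)}\le C\|\dbar_{J'}\xi\|_{L^2(\Omega)}\le C'\|J'-i\|_{C^0}.
$$
Applying the formal adjoint of $\dbar_{J'}$ gives a uniformly elliptic second order
equation for each component of~$h$.  Interior Schauder estimates then bound
$\|h\|_{C^m(K)}$ by a constant times
$\|h\|_{L^2}+\|\dbar_{J'}\xi\|_{C^{m+2}}$.  Set $f:=\xi-h$.
\end{proof}

\begin{lemma}
\label{lemma:extend}
Let $W\to P$ be a complex family and $\Omega$ a Stein open subset of a fiber~$W_p$.
Every holomorphic function on $\Omega$ extends to an analytic function on an open
neighborhood of $\Omega$ in~$W$.
\end{lemma}

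\begin{proof}
The set $\Omega$ is a closed Stein subvariety of the complex space
$W_\CC\setminus(W_p\setminus\Omega)$.  It has a Stein neighborhood there by Siu's
theorem, and the function extends to that neighborhood by Cartan's Theorem~B.  Now
restrict to~$W$.
\end{proof}

\section{Proof of the approximation theorem}
\label{sec:proof}

We cover $X_1$ by boxes of size $r$ and divide them into a bounded number of
classes, each consisting of widely separated boxes.  The classes are then treated
one after another.  This way of organizing a construction at a small scale is
borrowed from Donaldson \cite{Donaldson}.

All $O(\cdot)$ estimates refer to $r\to0$ and are uniform in the box and in
$p\in P=B\times I^{N(r)}$.  For a fiberwise tensor $S$, we use the scaled norms
$$
\|S\|_m:=\sup\sum_{j\le m}r^j|\nabla^jS|,
$$
where $\nabla$ is the fiberwise Levi-Civita connection.

\begin{defn}
A collection of closed sets $A_r\subset X\times I^{N(r)}$ is \defin{good} if there
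exists $\epsilon>0$ such that, for all small~$r$, there are an almost complex
structure $J'$ on $X\times I^N$ and an open set $W$ satisfying:
\begin{enumerate}
\item[(i)] $\|J'-J\|_m=O(r)$ for each $m$;
\item[(ii)] $W\to P$ is a complex family with underlying structure~$J'$, and $W$
contains the fiberwise $\epsilon r$-neighborhood of $L_r\cap A_r$;
\item[(iii)] over $B_0\times I^N$, $W$ is the given complex family
$X|_{B_0}\times I^N$.
\end{enumerate}
\end{defn}

It suffices to find good sets containing $X_1\times I^N$; we can then take $Y:=W$.

\subsection{Boxes}

Choose compact neighborhoods $B_1'\subset\Int B_1$ of $B_0$ such that $X$ is a
complex family over~$B_1$, with both sets empty if $B_0$ is.  Then
$\pi^{-1}(B_1')\times I^N$ is good: take $J'=J$ and
$W=\pi^{-1}(\Int B_1)\times I^N$.

Cover the compact set $X_1\setminus\pi^{-1}(\Int B_1')$ by finitely many sets
$U'\times R'$ of the following kind.  There is a chart with image $U\times R$,
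where $U\subset B\setminus B_0$ is open and $R\subset\CC^n$ is an open ball, and
$U'\subset U$ and $R'\subset R$ are compact.  In this chart, $J$ and the metric are
within $1/100$ of the standard ones and have bounded fiber derivatives of each
order.  Fix also a compact neighborhood $U''\subset U$ of~$U'$.  None of these
choices depends on~$r$.

For each chart, take a maximal $r$-separated set of \defin{centers} $a\in R'$.
Divide them into classes so that distinct centers in one class are more than $100r$
apart.  By a volume count, this can be done with a number of classes that depends
only on~$n$.  For each center define
$$
\phi_a(b,x):=\frac1{2r}\big(1-iJ(b,a)\big)(x-a)\in\CC^n .
$$
The linear part is complex linear from $J(b,a)$ to~$i$, and it differs from $1/r$
times the identity by at most $1/(100r)$.  Use $\xi=\phi_a$ as the fiber coordinate
on the \defin{box} $\{|\phi_a|\le10\}$.  There we have $J=i+O(r)$ in $C^m$ for
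every~$m$, and the $C^m$-norms in these coordinates are uniformly equivalent to the
scaled norms.  Distances in these coordinates agree with $1/r$ times fiber
distances up to a factor less than~$2$.  Boxes in the same class are disjoint, and
the sets
$$
Q_a:=\{b\in U',\ |\phi_a|\le2\}\times I^N
$$
cover $U'\times R'\times I^N$.  The total number of classes is bounded
independently of~$r$, so Theorem~\ref{thm:approx} follows by finitely many
applications of the next result.

\begin{prop}
\label{prop:step}
If $(A_r)$ is good, then so is $A_r\cup\bigcup_aQ_a$, where $a$ ranges over one
class of centers in one chart.
\end{prop}

\subsection{The inductive step}

Let $\epsilon\le1$, $J'$ and $W$ be as in the definition of goodness for~$A_r$.
The boxes in the class are disjoint, so we can work in each of them separately
provided the estimates are uniform.  We drop the index $a$ from $\phi_a$ and~$Q_a$.

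\medskip
\textbf{Step 1: Choosing Stein domains.}
For $p\in U''\times I^N$, let $E_p\subset\CC^n$ be the image under $\phi$ of
$$
(L_r\cap A_r)_p\cap\{|\phi|\le5\}.
$$
The union of the sets $\{p\}\times E_p$ is compact.  By (ii), $J'_p$ is integrable
on $\mathcal N_{\epsilon/2}(E_p)$, and this set lies in~$W_p$.

Let $\mathfrak E$ consist of all Hausdorff limits of sequences of nonempty sets
$E_p$ with $r\to0$, where the center and $p$ are allowed to vary.  This family is
compact.  Each member lies in an analytic curve, because $(L_r)$ is asymptotically
holomorphic.  Apply Lemma~\ref{lemma:stein} to $\mathfrak E$ and $\epsilon/2$,
obtaining $\epsilon'$ and a finite list of domains.  These do not depend on~$r$.
For small $r$, every nonempty $E_p$ is within $\epsilon'$ of~$\mathfrak E$, so some
domain $\Omega$ on the list satisfies
$$
\mathcal N_{4\epsilon'}(E_p)\subset\Omega\subset\overline\Omega\subset
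\mathcal N_{\epsilon/2}(E_p).
$$
Define the compact set
$$
F:=\{(p,\xi)\mid p\in U''\times I^N,\ |\xi|\le4,\ \dist(\xi,E_p)\le\epsilon'\}
\subset W.
$$

\medskip
\textbf{Step 2: A new chart near one fiber.}
Fix $p\in U''\times I^N$ with $E_p\ne\emptyset$.  Apply
Lemma~\ref{lemma:coordinates} to $J'_p$ on~$\Omega$, taking for $K$ the set of
points of $\Omega$ at distance at least $\epsilon'$ from its complement.  By (i),
we obtain a $J'_p$-holomorphic map $f:\Omega\to\CC^n$ with
$\|f-\mathrm{id}\|_{C^m(K)}=O(r)$ for each~$m$.  The constants are uniform because
the list of domains is finite.  By Lemma~\ref{lemma:extend}, $f$ extends to an
analytic map $\tilde f$ on a neighborhood of $\Omega$ in~$W$.

Choose a cutoff function $\beta$ on $\CC^n$ that equals $1$ on
$\mathcal N_{2\epsilon'}(E_p)$, is supported in
$\mathcal N_{3\epsilon'}(E_p)\subset K$, and has $C^m$-norms bounded in terms of
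$m$ and $\epsilon'$ alone.  Over a small neighborhood $P_p\subset U\times I^N$
of~$p$, define on the whole box
$$
G^p:=\phi+(\beta\circ\phi)\,(\tilde f-\phi).
$$
After shrinking $P_p$, we can arrange two things.  First, since $F$ is compact, its
fibers over $P_p$ lie in $\mathcal N_{2\epsilon'}(E_p)$.  Thus $G^p$ equals
$\tilde f$, and is analytic, near $F|_{P_p}$.  Second, by continuity, the
restriction of $G^p$ to each fiber over $P_p$ is within $r$ of its restriction to
the fiber over $p$ in $C^m$, for all $m\le1/r$.  Thus $G^p-\phi=O(r)$ in $C^m$ for
each fixed~$m$.

If $E_p=\emptyset$, choose $P_p$ so that $F|_{P_p}$ is empty, and put $G^p:=\phi$.

\medskip
\textbf{Step 3: Patching over the parameter space.}
Cover $U''\times I^N$ by finitely many of the sets~$P_{p_j}$.  Choose nonnegative
PL functions $\lambda_j$ supported in~$P_{p_j}$ whose sum is $1$ near
$U''\times I^N$.  Over that neighborhood, set
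$$
G:=\sum_j\lambda_j\,G^{p_j}.
$$
The $\lambda_j$ are constant on fibers, so convexity gives $G-\phi=O(r)$ in each
$C^m$-norm, however many terms there are.  They are also analytic after subdividing
$P$, so $G$ is analytic on an open set $V$ with $F\subset V\subset W$.  For small
$r$, $G$ is $C^1$-close to the identity on a ball in each fiber, and hence is an
embedding there.  The pullback $G^*i$ is thus an almost complex structure on the
box, with
\begin{equation}
\label{eqn:pullback}
\|G^*i-J\|_m=O(r)\ \text{ for each $m$},\qquad G^*i=J'\ \text{ on $V$}.
\end{equation}

\medskip
\textbf{Step 4: Gluing in the chart.}
Let $\chi:=\chi_1(b)\chi_2(\phi)$, where $\chi_1$ and $\chi_2$ are fixed cutoff
functions such that $\chi_1=1$ near $U'$, $\supp\chi_1\subset\Int U''$,
$\chi_2=1$ on $\{|\xi|\le3\}$ and $\supp\chi_2\subset\{|\xi|<4\}$.  Define
$$
J'':=\Pi\big((1-\chi)J'+\chi\,G^*i\big),
$$
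which equals $J'$ outside $\supp\chi$.  By \eqref{eqn:pullback}, $J''$
satisfies~(i).  Put
$$
W_{\mathrm{old}}:=(W\setminus\supp\chi)\cup V,\qquad
W_{\mathrm{new}}:=\Int\{\chi=1\},\qquad
W'':=W_{\mathrm{old}}\cup W_{\mathrm{new}}.
$$
On $W_{\mathrm{old}}$ we have $J''=J'$, and we keep the atlas of~$W$.  On
$W_{\mathrm{new}}$ we have $J''=G^*i$, and we use the single chart $(p,G)$.  The
overlap is contained in~$V$, where $G$ is analytic with invertible fiber
derivative.  By the holomorphic inverse function theorem, the new chart is
compatible with the old ones.  So $W''$ is a complex family with underlying
structure~$J''$.  We do this simultaneously in all boxes of the class, removing all
the sets $\supp\chi$ from $W$ and passing to a common subdivision of~$P$.
Condition~(iii) persists because $U\cap B_0=\emptyset$.

It remains to check that $W''$ contains the fiberwise $(\epsilon'r/2)$-neighborhood
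of $L_r\cap(A_r\cup Q)$.  A point within that distance of $Q$ has $b\in U'$ and
$|\phi|<3$, so it lies in~$W_{\mathrm{new}}$.  Now let $x$ be within that distance
of a point $x'\in L_r\cap A_r$; in particular $x\in W$.  If $x$ is not in any of
the sets $\supp\chi$, then $x\in W_{\mathrm{old}}$.  Otherwise $b\in U''$,
$|\phi(x)|<4$ and $|\phi(x)-\phi(x')|\le\epsilon'$.  Then $\phi(x')\in E_p$, so
$x\in F\subset V$.  This proves (ii) with $\epsilon'/2$ in place of~$\epsilon$,
and completes the proofs of Proposition~\ref{prop:step} and
Theorem~\ref{thm:approx}. \qed

\appendix

\section{Formal properties of the Grothendieck groups}
\label{sec:formal}

The arguments here are routine, and apply to both kinds of families.

\begin{proof}[Proof of Lemma~\ref{lemma:homotopy}]
The dualizing complex of $[0,1]$ is the cone of the map
$\ZZ_{[0,1]}\to\ZZ_{\{0\}}\oplus\ZZ_{\{1\}}$ given by restriction with signs
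$(-,+)$.  The composition
$$
\ZZ_{[0,1]}\to\ZZ_{\{0\}}\oplus\ZZ_{\{1\}}\to\DD_{[0,1]}
$$
is therefore zero.  Take the exterior product with $\DD_B$, pull back to the cycle
space, and apply $H^*_c$.  The resulting zero map sends $\Theta$ to the difference
of the images of its two restrictions.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:onefamily}]
Vanishing in the colimit means that, in the direct sum of the groups of all
families, $\alpha$ is a finite sum of terms $(g_j)_*\gamma_j-\gamma_j$.  Here each
$g_j:(X_j\to B_j)\to(X_j'\to B_j')$ is a morphism of almost complex families.
Form the disjoint union of the finitely many families involved.  For each $j$,
attach a cylinder $B_j\times[0,1]$ to the base, by the identity at $0$ and by $g_j$
at~$1$.  Over this cylinder, place the open subfamily
$$
\big(X_j\times[0,1]\big)\cup\big(X_j'|_{B_j}\times(0,1]\big)\subset
X_j'|_{B_j}\times[0,1].
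$$
Near any point of one of the original families, the glued space is the pullback of
that family under the retraction of the adjacent cylinders.  It is therefore an
almost complex family.

The class $\gamma_j$ extends to a constant class on
$\zZ_k(X_j/B_j)\times[0,1]$.  By Lemma~\ref{lemma:homotopy}, $\gamma_j$ and
$(g_j)_*\gamma_j$ have the same image in the group of the glued family, so
$\alpha$ has image zero.  Finally, attach one end of a further cylinder
$B_0\times[0,1]$ to~$B_0$, with the product family $X_0\times[0,1]$ over it, and
identify $B_0$ with the free end.  The family is complex near that end, and
$\alpha$ still has image zero by Lemma~\ref{lemma:homotopy}.
\end{proof}

\begin{thebibliography}{MNOP}

\bibitem[Alm]{Almgren} F.~J. Almgren, \emph{The homotopy groups of the integral
cycle groups}, Topology \textbf{1} (1962), 257--299.

\bibitem[BS]{BS} S.~Bai and M.~Swaminathan, \emph{Bifurcations of embedded curves
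and towards an extension of Taubes' Gromov invariant to Calabi-Yau $3$-folds},
arXiv:2106.01206.

\bibitem[Bre]{Bredon} G.~E. Bredon, \emph{Sheaf theory}, 2nd ed., Springer, 1997.

\bibitem[BP]{BP} J.~Bryan and R.~Pandharipande, \emph{On the rigidity of stable
maps to Calabi-Yau threefolds}, Geom. Topol. Monogr. \textbf{8} (2006), 97--104.

\bibitem[DSS]{DSS} C.~De~Lellis, E.~Spadaro and L.~Spolaor, \emph{Regularity theory
for $2$-dimensional almost minimal currents I, II, III}, Trans. Amer. Math. Soc.
\textbf{370} (2018); Ann. PDE \textbf{3} (2017); J. Differential Geom.
\textbf{116} (2020).

\bibitem[Dem]{Demailly} J.-P. Demailly, \emph{Complex analytic and differential
geometry}, online book, 2012.

\bibitem[DW1]{DWassoc} A.~Doan and T.~Walpuski, \emph{On counting associative
submanifolds and Seiberg-Witten monopoles}, arXiv:1712.08383.

\bibitem[DW2]{DW} A.~Doan and T.~Walpuski, \emph{Castelnuovo's bound and rigidity
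in almost complex geometry}, Adv. Math. \textbf{379} (2021); arXiv:1809.04731.

\bibitem[Don]{Donaldson} S.~K. Donaldson, \emph{Symplectic submanifolds and
almost-complex geometry}, J. Differential Geom. \textbf{44} (1996), 666--705.

\bibitem[Fed]{Federer} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[Ham]{Hamilton} R.~S. Hamilton, \emph{Deformation of complex structures on
manifolds with boundary I: the stable case}, J. Differential Geom. \textbf{12}
(1977), 1--45.

\bibitem[IP]{IP} E.-N. Ionel and T.~H. Parker, \emph{The Gopakumar-Vafa formula for
symplectic manifolds}, Ann. of Math. \textbf{187} (2018), 1--64.

\bibitem[KT]{KT} I.~Karpov and F.~Thimm, \emph{Universal curve counting in
Calabi-Yau $4$-folds}, arXiv:2611.02717.

\bibitem[Kin]{King} J.~R. King, \emph{The currents defined by analytic varieties},
Acta Math. \textbf{127} (1971), 185--220.

\bibitem[Lan]{Landweber} P.~S. Landweber, \emph{Complex structures on open
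manifolds}, Topology \textbf{13} (1974), 69--75.

\bibitem[MNOP]{MNOP} D.~Maulik, N.~Nekrasov, A.~Okounkov and R.~Pandharipande,
\emph{Gromov-Witten theory and Donaldson-Thomas theory I, II}, Compos. Math.
\textbf{142} (2006), 1263--1304.

\bibitem[Nar]{Narasimhan} R.~Narasimhan, \emph{A note on Stein spaces and their
normalisations}, Ann. Scuola Norm. Sup. Pisa \textbf{16} (1962), 327--333.

\bibitem[PP]{PP} R.~Pandharipande and A.~Pixton, \emph{Gromov-Witten/Pairs
correspondence for the quintic $3$-fold}, J. Amer. Math. Soc. \textbf{30} (2017),
389--449.

\bibitem[PT]{PT} R.~Pandharipande and R.~P. Thomas, \emph{Curve counting via stable
pairs in the derived category}, Invent. Math. \textbf{178} (2009), 407--447.

\bibitem[Par]{Pardon} J.~Pardon, \emph{Universally counting curves in Calabi-Yau
threefolds}, arXiv:2308.02948, version of August 2025.

\bibitem[Sik]{Sikorav} J.-C. Sikorav, \emph{Singularities of $J$-holomorphic
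curves}, Math. Z. \textbf{226} (1997), 359--373.

\bibitem[Siu]{Siu} Y.-T. Siu, \emph{Every Stein subvariety admits a Stein
neighborhood}, Invent. Math. \textbf{38} (1976), 89--100.

\bibitem[Tau]{Taubes} C.~H. Taubes, \emph{Counting pseudo-holomorphic submanifolds
in dimension $4$}, J. Differential Geom. \textbf{44} (1996), 818--893.

\bibitem[Wen]{Wendl} C.~Wendl, \emph{Transversality and super-rigidity for multiply
covered holomorphic curves}, Ann. of Math. \textbf{198} (2023), 93--230.

\bibitem[WB]{WB} H.~Whitney and F.~Bruhat, \emph{Quelques propri\'et\'es
fondamentales des ensembles analytiques-r\'eels}, Comment. Math. Helv. \textbf{33}
(1959), 132--160.

\end{thebibliography}

\end{document}
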